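\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cro}{cr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[A converse to Kasteleyn's formula]{A converse to Kasteleyn's formula on higher genus surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The perfect matchings of a graph on a surface of genus $g$ are counted by a linear combination of $4^g$ Pfaffians.
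We prove a converse: every sum of Pfaffians over $2g$ Boolean variables is the matching sum of a weighted graph of polynomial size on that surface.
The construction uses commuting labels resembling those by which ghor algebras detect homology.
It follows that the largest Pfaffian number in genus $g$ is exactly $4^g$, and that the number of terms cannot be lowered by allowing read-once Pfaffians of arbitrary size, or limits.
Furthermore, counting perfect matchings in time $(4-\varepsilon)^g n^{O(1)}$ would refute the strong exponential time hypothesis.
We also obtain sharp bounds for non-orientable surfaces and for the Ising model.
\end{abstract}

\maketitle

\section{Introduction}

The perfect matchings of a planar graph are counted by a single Pfaffian.
On a closed orientable surface of genus $g$, they are counted by a linear combination of $4^g$ Pfaffians.
This was stated by Kasteleyn \cite{K}, and proved by Galluccio and Loebl \cite{GL} and by Tesler \cite{T}; the terms correspond to the spin structures of the surface \cite{CR}.
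However, the formula is only an upper bound, and it leaves two problems: whether $4^g$ Pfaffians are ever necessary, and whether an algorithm of any kind can avoid the factor $4^g$.

The first problem concerns the \textit{Pfaffian number} of a graph, the least number of Pfaffians of signed adjacency matrices that suffice.
Norine showed that it is never $2$, $3$ or $5$, and conjectured that it is always a power of $4$ \cite{N}.
Miranda and Lucchesi found a graph for which it is $6$ \cite{ML}.
It was shown to be unbounded only recently \cite{JLM}, and the best lower bound in terms of genus that we know of is $(8/3)^g$, due to Pant and Singh \cite{PS}.
For the Ising model, Loebl and Masbaum proved that $4^g$ is optimal within a particular class of signed matrices \cite{LM}.
For the second problem, Curticapean and Marx excluded running time $2^{o(g)}n^{O(1)}$ under the counting exponential time hypothesis \cite{CM}, which leaves the base undetermined.

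In this article we settle both problems, using labels that resemble those in the work of Baur and Beil on ghor algebras \cite{BB}.
They send each arrow of a quiver on a surface to a matrix unit times a monomial in commuting variables.
For geodesic ghor algebras, the label of a cycle then records exactly its homology class, up to a common factor \cite[Theorem 3.11]{BB}, and the surface contributes $2g$ independent parameters to the center \cite[Theorem B]{BB}.
Our construction passes instead from algebra to topology.
We begin with a quiver labeled by $2g$ commuting variables, and place it on the surface so that these labels record homology.
Since homotopy is forgotten, a variable may be read any number of times, and in any order, at no cost in genus.
Kasteleyn's sum over spin structures then becomes a sum over all values of the variables.

Let $\Sigma$ be a closed connected surface, and set
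$$b := 2 - \chi(\Sigma) = \dim H_1(\Sigma, \ZZ/2).$$
Thus $b = 2g$ if $\Sigma$ is orientable of genus $g$.
For a graph $G$ with edge weights $w$, let $Z(G,w)$ be the sum, over all perfect matchings, of the product of the weights of their edges.
Our first result is a converse to Kasteleyn's formula.

\begin{TheoremA} (Theorem \ref{converse}.)
Let $A(y)$ be a skew-symmetric matrix whose entries are complex polynomials in $y_1, \ldots, y_b$, given by algebraic branching programs of total size $s$.
Then there is a weighted graph $G$ embedded in $\Sigma$, with $O((s+b)^2)$ vertices, such that
$$Z(G,w) = \sum_{y \in \{0,1\}^b} \Pf A(y).$$
The same holds for sums of determinants, with $G$ bipartite.
\end{TheoremA}

In Section \ref{rank section} we deduce that no shorter formula exists, even if the matrices are allowed to be unrelated to the graph.
We make this precise as follows.

\begin{Definition} \label{rank def}
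A \textit{read-once Pfaffian} in variables $z_j$ is a polynomial
$$c \Pf \big( A_0 + \textstyle\sum_j z_j A_j \big),$$
where $c \in \CC$, the matrices are complex and skew-symmetric of any even size, and $\operatorname{rank} A_j \leq 2$ for $j \neq 0$.
A \textit{read-once determinant} is defined likewise, with square matrices and $\operatorname{rank} A_j \leq 1$ for $j \neq 0$.
These polynomials are multilinear.
For a multilinear polynomial $f$, let $\rk_{\Pf} f$ (resp.\ $\rk_{\det} f$) be the least $r$ such that $f$ lies in the Zariski closure of the set of sums of $r$ read-once Pfaffians (resp.\ determinants).
\end{Definition}

For example, the Pfaffian of an adjacency matrix, with an arbitrary complex multiple of a variable $z_e$ on each edge $e$, is read-once.
Denote by $Z_G := Z(G,z)$ the perfect matching polynomial of $G$.
Denote by $E_G := \sum_C \prod_{e \in C} z_e$ its Ising polynomial, where $C$ ranges over the sets of edges that have even degree at each vertex.

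\begin{TheoremB} (Theorems \ref{rank theorem}, \ref{ising}; Corollary \ref{pfaffian number}.)
\begin{enumerate}
\item If $\Sigma$ is orientable of genus $g$, then the largest Pfaffian number of a graph embedded in $\Sigma$ is $4^g$.
It is attained by a bipartite graph of maximum degree at most $3$.
\item For every $\Sigma$, the largest value of $\rk_{\Pf} Z_G$ over the graphs embedded in $\Sigma$ is $2^b$.
So is the largest value of $\rk_{\det} Z_G$ over the bipartite ones.
\item If $\Sigma$ is not the sphere, then $\rk_{\Pf} E_G = 2^b$ for every graph $G$ embedded in $\Sigma$ with sufficiently large face-width.
\end{enumerate}
\end{TheoremB}

In Section \ref{counting section} we turn to algorithms, and show that each handle can simulate two variables of a satisfiability problem.

\begin{TheoremC} (Theorem \ref{sat}, Corollary \ref{seth}.)
Counting the satisfying assignments of a Boolean formula in $b$ variables reduces in polynomial time to counting the perfect matchings of one unweighted bipartite graph embedded in $\Sigma$.
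Consequently, under the strong exponential time hypothesis, there is no $\varepsilon > 0$ for which perfect matchings can be counted in time $(4-\varepsilon)^g n^{O(1)}$ on orientable surfaces, or in time $(2-\varepsilon)^b n^{O(1)}$ on non-orientable surfaces.
\end{TheoremC}

\section{Preliminary definitions} \label{prelim}

\begin{Notation}
Graphs are finite and have no loops.
We denote by $R$ a commutative ring in which $2$ is invertible.
If $\Sigma$ is non-orientable, we also fix $\iota \in R$ with $\iota^2 = -1$.
Let $R_0$ be the subring generated by $\frac 12$, and by $\iota$ in the non-orientable case.
For a set $M$ of weighted edges, we write $w(M) := \prod_{e \in M} w(e)$.
\end{Notation}

Place the indices $1, \ldots, 2n$ of a skew-symmetric matrix $A$ in order on a circle.
For a set $M$ of disjoint pairs of indices, let $\cro(M)$ be the number of crossings among the corresponding chords.
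Then
\begin{equation} \label{pf}
\Pf A = \sum_M (-1)^{\cro(M)} \prod_{\{p<q\} \in M} A_{pq},
\end{equation}
where $M$ ranges over the pairings of all the indices.
Reordering the indices changes $\Pf A$ only by a sign.
For blocks $A$, $D$ of even size, we have the Schur formulas
\begin{equation} \label{schur}
\Pf \begin{pmatrix} A & C \\ -C^T & D \end{pmatrix} = \Pf(D) \Pf(A + CD^{-1}C^T) = \Pf(A) \Pf(D + C^T A^{-1} C),
\end{equation}
valid when $D$, respectively $A$, is invertible.
Moreover,
\begin{equation} \label{det}
\Pf \begin{pmatrix} 0 & B \\ -B^T & 0 \end{pmatrix} = \pm \det B,
\end{equation}
with a sign that depends only on the size of the square matrix $B$.

\begin{Definition}
A \textit{weighted adjacency matrix} of $G$ is the skew-symmetric matrix obtained by orienting the edges, and letting each edge $e$ from $p$ to $q$ contribute $c_e z_e$ to the entry $(p,q)$, where $c_e \in \CC$.
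It is \textit{signed} if each $c_e = \pm 1$.
The \textit{Pfaffian number} $\pf(G)$ is the least $r$ such that $Z_G$ is a real linear combination of the Pfaffians of $r$ signed adjacency matrices.
\end{Definition}

\begin{Theorem}[\cite{GL,T}] \label{upper}
If $G$ is embedded in $\Sigma$, then $Z_G$ is a complex linear combination of the Pfaffians of $2^b$ weighted adjacency matrices.
If $\Sigma$ is orientable of genus $g$, then $\pf(G) \leq 4^g$.
\end{Theorem}

A \textit{specialization} of a multilinear polynomial replaces each variable by a constant, or by a constant multiple of a variable, with no variable used twice.
This operation is linear and preserves read-once Pfaffians and determinants.
It therefore does not increase $\rk_{\Pf}$ or $\rk_{\det}$.

We describe algebraic branching programs in the language of labeled quivers used in \cite{BB}.

\begin{Definition}
A \textit{program} is a finite acyclic quiver $Q$ with two distinguished vertices: a source, with no incoming arrows, and a sink, with no outgoing arrows.
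Each arrow $a$ has a label $\bar a$ in a polynomial ring over $R$.
The assignment
$$a \mapsto \bar a \, e_{\operatorname{h}(a), \operatorname{t}(a)}$$
represents the path algebra of $Q$ in a matrix ring, and gives each path $p$ a label $\bar p$, the product of the labels of its arrows.
The \textit{value} of $Q$ is $\sum_p \bar p$, summed over the paths from the source to the sink.
Joining programs in series multiplies their values, and joining them in parallel adds their values.

A \textit{program matrix} is a skew-symmetric matrix of even size in which some entries above the diagonal are given as values of programs, and the others are zero.
Its \textit{size} is the number of its rows plus the total number of vertices and arrows of these programs.
It is \textit{bipartite} if its indices are colored black and white so that programs occur only between indices of different colors.
\end{Definition}

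\section{From labels to homology: bands and crossings} \label{bridge}

We begin with three standard operations on weighted graphs.

\begin{Lemma} \label{moves}
The following operations preserve $Z(G,w)$, the embedding in $\Sigma$, and the property of being bipartite.
\begin{itemize}
\item[(i)] Replace an edge of weight $u+v$ by two parallel edges of weights $u$ and $v$.
\item[(ii)] Replace an edge of weight $uv$ by a path of three edges of weights $u, 1, v$.
\item[(iii)] Replace a vertex by a path of two edges of weight $1$, and divide its old edges between the ends of the path in two consecutive blocks.
\end{itemize}
In particular, $G$ can be made simple and of maximum degree at most $3$ by adding edges of weight $1$, with a linear increase in size.
\end{Lemma}

\begin{proof}
Claim (i) is clear.
In (ii), a perfect matching contains either the middle edge or both outer edges.
In (iii), the middle vertex is matched to one end of the path, and so exactly one old edge is used.
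For the last statement, apply (ii) with $v=1$ to each edge, and then apply (iii) repeatedly to the vertices of degree at least $4$.
\end{proof}

The next lemma uses the crossover gadget of matchgate theory; see \cite{CG}.

\begin{Lemma} \label{uncross}
Let $(H,w)$ be drawn in $\Sigma$ with $k$ crossing points, at each of which exactly two distinct edges cross transversely.
Let $\cro_{\Sigma}(M)$ be the number of these points at which both edges belong to $M$.
Then there is a weighted graph $G$ embedded in $\Sigma$, with $6k$ more vertices than $H$, such that
$$Z(G,w) = \sum_{M} (-1)^{\cro_{\Sigma}(M)} w(M),$$
where $M$ ranges over the perfect matchings of $H$.
Each edge of $H$ passes its weight to one edge of $G$, and the other weights are $\pm 1$.
If $H$ is bipartite, then so is $G$.
\end{Lemma}

\begin{proof}
Let $\Gamma$ be the $2 \times 3$ grid with top row $1,5,2$ and bottom row $4,6,3$.
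Give the edge $56$ weight $-1$, and the other six edges weight $1$.
For $S \subseteq \{1,2,3,4\}$, the matching sum of $\Gamma \setminus S$ is zero if $|S|$ is odd, and otherwise is
$$\begin{array}{c|c|c|c|c|c}
S & \emptyset & 13,\ 24 & 14,\ 23 & 12,\ 34 & 1234 \\ \hline
Z(\Gamma \setminus S) & 1+1-1 & 1 & 1-1 & 0 & -1
\end{array}$$
Cut two edges at a crossing point, and attach the four loose ends in cyclic order to the corners $1,2,3,4$ of a small copy of $\Gamma$.
Put the weight of each cut edge on one of its halves, and weight $1$ on the other.
By the table, the only nonzero contributions use both halves of a cut edge or neither, and a factor $-1$ appears precisely when both cut edges are used.
Thus the signed sum is unchanged, and there is one less crossing point.
We conclude by induction on $k$.

Finally, the color classes of $\Gamma$ are $\{1,2,6\}$ and $\{3,4,5\}$.
If the graph is bipartite, then the two loose ends that lead to black vertices are adjacent in the cyclic order.
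Attaching these to $1$ and $2$ keeps the graph bipartite.
\end{proof}

We now introduce one commuting variable $t_h$ for each of the $b$ homology directions of $\Sigma$.

\begin{Definition}
A \textit{pencil} is a skew-symmetric matrix $A(t)$ of even size, each of whose entries is an element of $R$ or one of $\pm t_1, \ldots, \pm t_b$, such that each row contains at most one entry of the latter kind.
The \textit{graph} of $A(t)$ has a vertex for each index and an edge for each nonzero entry above the diagonal.
\end{Definition}

The following is a skew-symmetric form of Valiant's passage from programs to determinants \cite{V1}.

\begin{Lemma} \label{pencil}
Let $A$ be a program matrix of size $s$ with labels in $R \cup \{t_1, \ldots, t_b\}$.
Then there is a pencil $A'$ with $O(s)$ rows and $O(s)$ nonzero entries such that $\Pf A' = \pm \Pf A$.
Each nonzero entry above the diagonal of $A'$ is $\pm 1$ or is, up to sign, the label of an arrow, and no arrow is used twice.
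If $A$ is bipartite, then so is the graph of $A'$.
\end{Lemma}

\begin{proof}
Subdivide each arrow into three, with the old label in the middle and the label $1$ on the other two.
There are then no parallel arrows, and no arrow joins a source to a sink.

Consider the program in an entry $(p,q)$, and let $V$ be its set of vertices other than the source and sink.
For $u,v \in V$, let $N_{uv}$ be the label of the arrow $u \to v$; let $\alpha_v$ be the label of the arrow from the source to $v$; and let $\beta_v$ be the label of the arrow from $v$ to the sink.
Missing arrows have label $0$.
Since $N$ is nilpotent, the value of the program is $\alpha (I-N)^{-1} \beta$, and $\det(I-N) = 1$.

Replace the entry $(p,q)$ by $0$, and adjoin indices $v^-$, $v^+$ for $v \in V$, with
$$A'_{p,v^-} = \alpha_v, \qquad A'_{v^+,q} = \beta_v, \qquad A'_{v^-,u^+} = (I-N)_{uv}.$$
The remaining new entries are determined by skew-symmetry or are zero.
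The block on the new indices and its inverse are
$$D = \begin{pmatrix} 0 & (I-N)^T \\ -(I-N) & 0 \end{pmatrix}, \qquad D^{-1} = \begin{pmatrix} 0 & -(I-N)^{-1} \\ ((I-N)^T)^{-1} & 0 \end{pmatrix}.$$
Thus the only possibly nonzero entries of $CD^{-1}C^T$ in (\ref{schur}) are $\alpha(I-N)^{-1}\beta$ in position $(p,q)$, and its negative in position $(q,p)$.
Furthermore, $\Pf D = \pm 1$ by (\ref{det}).
The Pfaffian is therefore unchanged up to sign.

Do this for each program.
A middle arrow $u \to v$ is the only arrow leaving $u$ and the only arrow entering $v$.
Hence rows $u^+$ and $v^-$ contain no other label, and the result is a pencil.
In the bipartite case, give $v^+$ the color of $p$, and $v^-$ the color of $q$.
\end{proof}

For $y \in \{0,1\}^b$ define $t(y) \in R^b$, and define a polynomial $\kappa(t)$, by
\begin{equation} \label{kappa}
\begin{array}{lll}
t_h(y) = (-1)^{y_h}, & \kappa = \displaystyle\prod_{j=1}^g (1 + t_{2j-1} + t_{2j} - t_{2j-1}t_{2j}) & \text{ if $\Sigma$ is orientable;} \\[3ex]
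t_h(y) = (-1)^{y_h}\iota, & \kappa = \displaystyle\prod_{h=1}^b (1 + t_h) & \text{ otherwise.}
\end{array}
\end{equation}
In the first case each factor of $\kappa(t(y))$ is $\pm 2$.
In the second case $1 + t_h$ has inverse $(1-t_h)/2$.
Thus $\kappa(t(y))$ is always a unit.
The following identities, which also underlie Theorem \ref{upper} (compare \cite{T,CX}), are checked by considering $r,r'$ modulo $2$, and $r$ modulo $4$, respectively:
\begin{equation} \label{fourier}
\sum_{t,t' = \pm 1} \frac{t^r t'^{r'}}{1+t+t'-tt'} = (-1)^{rr'}, \qquad \qquad \sum_{t = \pm \iota} \frac{t^r}{1+t} = (-1)^{\binom r2}.
\end{equation}

\begin{Proposition} \label{bands}
Let $A(t)$ be a pencil with at most $s$ rows and at most $s$ nonzero entries.
Then there is a weighted graph $G$ embedded in $\Sigma$, with $O(s^2)$ vertices and edges, such that
$$Z(G,w) = \pm \sum_{y \in \{0,1\}^b} \frac{\Pf A(t(y))}{\kappa(t(y))}.$$
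Each weight is $\pm 1$ or is, up to sign, a constant entry above the diagonal of $A$, and no entry is used twice.
If the graph of $A$ is bipartite, then so is $G$.
\end{Proposition}

\begin{proof}
Present $\Sigma$ as a disc $P$ with $b$ bands attached, capped off by a second disc.
If $\Sigma$ is orientable, take the bands untwisted, with bands $2j-1$ and $2j$ interlaced and no other pair interlaced.
Otherwise, take each band to have a half twist, with no pair interlaced.

(i) We first draw the graph $H$ of $A$ in $\Sigma$.
Call an edge with entry $\pm t_h$ a \textit{band edge of type $h$}.
Since $A$ is a pencil, no two band edges share a vertex.
We may therefore draw all the band edges of type $h$ as disjoint strands that run along band $h$, with their ends on $\partial P$.
Place the remaining vertices elsewhere on $\partial P$, and draw the remaining edges as chords of $P$, with no three through a common interior point.
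All the crossings then lie in $P$.
Renumber the indices in their order along $\partial P$; this changes $\Pf A$ only by a sign.

(ii) We now compare the crossings in $\Sigma$ with those in (\ref{pf}).
Write a perfect matching of $H$ as $M = M_0 \sqcup M_1$, where $M_1$ consists of the band edges.
Then $\cro_{\Sigma}(M) = \cro(M_0)$.
Let $r_h$ be the number of edges of type $h$ in $M_1$.

Regard the band edges for a moment as chords.
The strands of an untwisted band give pairwise disjoint chords, and those of a twisted band give pairwise crossing chords.
Strands of different bands give crossing chords precisely when the bands are interlaced.
Thus
$$\cro(M_1) = \sum_{j=1}^g r_{2j-1}r_{2j} \qquad \text{ or } \qquad \cro(M_1) = \sum_{h=1}^b \binom{r_h}{2},$$
according as $\Sigma$ is orientable or not.
By (\ref{fourier}), in both cases
\begin{equation} \label{class sign}
\sum_{y \in \{0,1\}^b} \frac{\prod_h t_h(y)^{r_h}}{\kappa(t(y))} = (-1)^{\cro(M_1)}.
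\end{equation}

If $e = \{p<q\}$ is in $M$, then the number of chords of $M$ that cross $e$ has the parity of $q-p-1$, because the other indices between $p$ and $q$ are matched among themselves.
Summing over $e \in M_1$ counts each crossing between $M_0$ and $M_1$ once, and each crossing within $M_1$ twice.
Whence
\begin{equation} \label{parity}
\cro(M) \equiv \cro(M_0) + \cro(M_1) + \sum_{\{p<q\} \in M_1} (q-p-1) \pmod 2.
\end{equation}

(iii) Finally, we choose the weights.
Give a chord $\{p<q\}$ the weight $A_{pq}$.
Give a band edge $\{p<q\}$ with $A_{pq} = \epsilon t_h$, $\epsilon = \pm 1$, the weight $(-1)^{q-p-1}\epsilon$.
By (\ref{pf}) and (\ref{parity}),
$$\Pf A(t) = \sum_M (-1)^{\cro(M_0) + \cro(M_1)} \, w(M) \prod_h t_h^{r_h}.$$
Therefore, by (\ref{class sign}),
$$\sum_{y \in \{0,1\}^b} \frac{\Pf A(t(y))}{\kappa(t(y))} = \sum_M (-1)^{\cro(M_0)} w(M) = \sum_M (-1)^{\cro_{\Sigma}(M)} w(M).$$
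There are $O(s^2)$ crossing points, and so Lemma \ref{uncross} gives the required graph.
\end{proof}

\begin{Remark}
The monomial $\prod_h t_h^{r_h}$ plays the role of the label of a cycle in \cite{BB}.
If $M$, $M'$ are perfect matchings of $H$, then $(r_h - r'_h)_h$ modulo $2$ is the homology class of the cycle $M \triangle M'$, in the basis given by the cores of the bands.
The sign in (\ref{class sign}) depends on the numbers $r_h$ alone, and not on the order in which the bands are traversed.
This is why one band can serve every occurrence of a variable.
\end{Remark}

\begin{Theorem} \label{converse}
Let $A(y)$ be a program matrix of size $s$ whose labels are elements of $R$, or are of the form $y_h$ or $1-y_h$ with $1 \leq h \leq b$.
Then there is a simple weighted graph $G$ embedded in $\Sigma$, of maximum degree at most $3$ and with $O((s+b)^2)$ vertices, such that
$$Z(G,w) = \sum_{y \in \{0,1\}^b} \Pf A(y).$$
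Each weight lies in $R_0$ or is, up to sign, the constant label of an arrow, and no arrow is used twice.
If $A$ is bipartite, then so is $G$.
The construction takes polynomially many steps.
\end{Theorem}

\begin{proof}
By (\ref{kappa}), we have $y_h = (1-t_h)/2$ if $\Sigma$ is orientable, and $y_h = (1+\iota t_h)/2$ otherwise.
Each arrow labeled $y_h$ or $1-y_h$ may thus be replaced by a program of bounded size with labels in $R_0 \cup \{t_h\}$.
The polynomial $\kappa$ is the value of a program of size $O(b+1)$, obtained by joining its factors in series.
Adjoin to $A$ a diagonal $2 \times 2$ block with upper entry $\kappa$.
The Pfaffian of the resulting program matrix at $t(y)$ is $\kappa(t(y)) \Pf A(y)$.

Lemma \ref{pencil} and Proposition \ref{bands} now give a graph with matching sum $\pm \sum_y \Pf A(y)$.
The sign is determined by the construction; if it is negative, add a disjoint edge of weight $-1$.
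Finally, apply Lemma \ref{moves}.
\end{proof}

By (\ref{det}), the theorem includes sums of determinants, with $G$ bipartite.

\begin{Remark}
For the sphere, Theorem \ref{converse} recovers the known fact that planar matching sums express all determinants \cite{FKL}.
\end{Remark}

\section{Optimality of the formula and of the algorithm}

\subsection{The number of Pfaffians} \label{rank section}

Let $V$ be the $2^m$-dimensional space of complex multilinear polynomials in $x_1, \ldots, x_m$.
Set
$$X := \bigoplus_{j=1}^m \begin{pmatrix} 0 & x_j \\ -x_j & 0 \end{pmatrix}, \qquad X' := \operatorname{diag}(x_1, \ldots, x_m).$$
Call $c \Pf(K+X)$ a \textit{standard Pfaffian}, and $c \det(K'+X')$ a \textit{standard determinant}.
Here $c \in \CC$, $K$ is a complex skew-symmetric $2m \times 2m$ matrix, and $K'$ is a complex $m \times m$ matrix.
Each of these two families is parametrized by an affine space of dimension at most $2m^2$.

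We first show that large matrices give nothing more.
A similar size reduction for read-once determinants appears in \cite{AJ}.

\begin{Lemma} \label{compress}
Each read-once Pfaffian (resp.\ determinant) in $x_1, \ldots, x_m$ lies in the Zariski closure of the set of standard Pfaffians (resp.\ determinants).
\end{Lemma}

\begin{proof}
A skew-symmetric matrix of rank at most $2$ has the form $uv^T - vu^T$.
Thus a read-once Pfaffian is a scalar multiple of $\Pf(A_0 + UXU^T)$ for some constant matrix $U$.
Its coefficients are polynomial in $A_0$, so we may assume that $A_0$ is invertible.
Apply (\ref{schur}) over $\CC(x)$ with blocks $A_0$, $U$, $X^{-1}$.
We obtain
$$\Pf(A_0 + UXU^T) = \Pf(A_0) \, \Phi(U^T A_0^{-1} U), \qquad \text{where } \ \Phi(L) := \frac{\Pf(X^{-1} + L)}{\Pf(X^{-1})}.$$
By (\ref{pf}), $\Phi(L)$ is an element of $V$ whose coefficients are polynomial in $L$.
If $L$ is invertible, then taking $A_0 = L^{-1}$ and $U = I$ shows that $\Phi(L)$ is a standard Pfaffian.
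Hence $\Phi(L)$ lies in the closure for every skew-symmetric $L$.

Similarly, a read-once determinant is a scalar multiple of $\det(A_0 + UX'W)$.
For $A_0$ invertible, this equals $\det(A_0) \det(I + X'L)$ with $L = WA_0^{-1}U$.
For $L$ invertible, $\det(I + X'L) = \det(L) \det(L^{-1} + X')$ is a standard determinant.
\end{proof}

The next proof is the classical argument that secant varieties grow strictly until they fill their span.

\begin{Lemma} \label{secant}
Suppose $r \geq 1$ and $2m^2 r < 2^m$.
Then there is a sum $f$ of $r$ standard Pfaffians such that $\rk_{\Pf} f = r$ and $f(0) \neq 0$.
The same holds for standard determinants and $\rk_{\det}$.
\end{Lemma}

\begin{proof}
Let $Y_j \subseteq V$ be the Zariski closure of the set of sums of $j$ standard Pfaffians, with $Y_0 = \{0\}$.
Then $Y_{j-1} + Y_1 \subseteq Y_j$.
By Lemma \ref{compress}, $Y_j$ is the set of polynomials with $\rk_{\Pf} \leq j$.
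Furthermore, $\dim Y_r \leq 2m^2r < 2^m$, and so $Y_r \neq V$.

Assume to the contrary that $Y_{r-1} = Y_r$.
Then $Y_{r-1} + Y_1 \subseteq Y_{r-1}$, and thus $Y_{r-1}$ contains all finite sums of elements of $Y_1$.
But each scalar multiple of a multilinear monomial is read-once, and so lies in $Y_1$.
Whence $Y_r = V$, a contradiction.

Consequently, the condition $f \notin Y_{r-1}$ defines a nonempty Zariski open subset of the affine space that parametrizes sums $f$ of $r$ standard Pfaffians.
So does the condition $f(0) \neq 0$, and the two subsets intersect.
The argument for determinants is identical.
\end{proof}

\begin{Proposition} \label{hard graph}
There is a simple weighted graph $(G,w)$ embedded in $\Sigma$, of maximum degree at most $3$, such that $f := Z(G,w)$ is a specialization of $Z_G$ and
$$\rk_{\Pf} f = 2^b, \qquad f(0) \neq 0.$$
The same holds with $\rk_{\det}$ in place of $\rk_{\Pf}$, and with $G$ bipartite.
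\end{Proposition}

\begin{proof}
Set $r = 2^b$ and $m = 2b+8$.
Then $2m^2r < 2^m$, since $(b+4)^2 < 2^{b+5}$.
Take $f$ as in Lemma \ref{secant}, and index its summands by $\{0,1\}^b$:
$$f = \sum_{v \in \{0,1\}^b} c_v \Pf(K_v + X).$$
Set
$$\delta_v(y) := \prod_{h:\, v_h = 1} y_h \prod_{h:\, v_h = 0} (1-y_h), \qquad K(y) := \sum_v \delta_v(y) K_v, \qquad c(y) := \sum_v \delta_v(y) c_v.$$
The polynomial $c(y)$, and each entry of $K(y)$, is the value of a program that consists of $2^b$ parallel paths of length $b+1$.
Add one further arrow, labeled $x_j$, from the source to the sink of the program in position $(2j-1,2j)$.
This presents
$$A(y) := (K(y) + X) \oplus \begin{pmatrix} 0 & c(y) \\ -c(y) & 0 \end{pmatrix}$$
as a program matrix over $R = \CC[x_1, \ldots, x_m]$, and $\sum_y \Pf A(y) = f$.

Let $(G,w)$ be given by Theorem \ref{converse}.
Each $x_j$ labels only one arrow.
Thus each weight is a complex number or one of the $\pm x_j$, and no $x_j$ occurs twice.
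Therefore $f = Z(G,w)$ is a specialization of $Z_G$.

For determinants, replace $K(y)+X$ by the bipartite matrix in (\ref{det}) with $B = K'(y) + X'$, and absorb the sign into $c(y)$.
\end{proof}

\begin{Theorem} \label{rank theorem}
The maximum of $\rk_{\Pf} Z_G$ over all graphs embedded in $\Sigma$, and the maximum of $\rk_{\det} Z_G$ over all bipartite graphs embedded in $\Sigma$, are both $2^b$.
Each is attained by a simple graph of maximum degree at most $3$.
\end{Theorem}

\begin{proof}
The Pfaffian of a weighted adjacency matrix is read-once.
If $G$ is bipartite, then it is also a read-once determinant, by (\ref{det}); it vanishes if the color classes have different sizes.
Thus both maxima are at most $2^b$, by Theorem \ref{upper}.
They are attained by the graphs of Proposition \ref{hard graph}, since specialization does not increase rank.
\end{proof}

\begin{Corollary} \label{pfaffian number}
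For each $g \geq 0$ there is a simple bipartite graph $G$ of maximum degree at most $3$, embedded in the orientable surface of genus $g$, such that $\pf(G) = 4^g$.
In particular, every power of $4$ is a Pfaffian number.
\end{Corollary}

\begin{proof}
For the bipartite graph of Theorem \ref{rank theorem} we have $4^g = \rk_{\det} Z_G \leq \pf(G) \leq 4^g$.
\end{proof}

\begin{Remark}
The graphs of Proposition \ref{hard graph} have $4^b (b+1)^{O(1)}$ vertices.
Thus Theorem \ref{rank theorem} is sharp in terms of the surface, but does not give a superpolynomial bound in terms of the number of vertices.
In contrast, the graphs of Section \ref{counting section} have polynomial size.
\end{Remark}

\subsection{The Ising model}

Suppose $\Sigma$ is not the sphere.
The \textit{face-width} of a graph embedded in $\Sigma$ is the least number of points in which a noncontractible closed curve meets it.
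We use the following theorem of Robertson and Seymour \cite{RS}: for each graph $G$ embedded in $\Sigma$ there is an integer $\omega$ such that every graph embedded in $\Sigma$ with face-width at least $\omega$ contains $G$ as a minor.

\begin{Theorem} \label{ising}
There is an integer $\omega(\Sigma)$ such that $\rk_{\Pf} E_H = 2^b$ for every graph $H$ embedded in $\Sigma$ with face-width at least $\omega(\Sigma)$.
\end{Theorem}

\begin{proof}
(i) We first recall the upper bound, which follows from a construction of Fisher \cite{F}.
Splitting a vertex into two vertices, joined by an edge of weight $1$, does not change $E_H$.
We may thus assume that all degrees are at most $3$.
Replace each vertex by a triangle with a pendant edge at each corner, all of weight $1$, and attach the old edges to distinct pendant vertices.
If an even number of the three pendant vertices is removed, then this gadget has exactly one perfect matching; otherwise it has none.
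Hence $E_H$ is a specialization of the perfect matching polynomial of a graph embedded in $\Sigma$, and $\rk_{\Pf} E_H \leq 2^b$ by Theorem \ref{upper}.

(ii) Let $(G,w)$ and $f$ be as in Proposition \ref{hard graph}, with $\rk_{\Pf} f = 2^b$.
We claim that $\rk_{\Pf} E_G \geq 2^b$.

Since $f(0) \neq 0$, there is a perfect matching $M_0$ of $G$ whose weights are nonzero constants.
For $\lambda \in \CC^*$, let $f_{\lambda}$ be the specialization of $E_G$ given by
$$z_e = (\lambda w(e))^{-1} \ \text{ for } e \in M_0, \qquad z_e = \lambda w(e) \ \text{ for } e \notin M_0.$$
All degrees in $G$ are at most $3$, and so an even set of edges $C$ is a vertex-disjoint union of cycles.
The exponent of $\lambda$ in its contribution is $|C \setminus M_0| - |C \cap M_0|$.
This is nonnegative, and vanishes precisely when each cycle of $C$ alternates with respect to $M_0$; that is, when $C = M \triangle M_0$ for a perfect matching $M$.
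The contribution is then $w(M)/w(M_0)$.
Thus $f_{\lambda}$ tends to $f/w(M_0)$ as $\lambda \to 0$.
The polynomials of rank at most $\rk_{\Pf} E_G$ form a closed cone, which proves the claim.

(iii) If the face-width of $H$ is large enough, then $G$ is obtained from $H$ by deleting edges and isolated vertices, and contracting a forest.
Setting $z_e = 0$ on the deleted edges, and $z_e = 1$ on the contracted edges, specializes $E_H$ to $E_G$.
Therefore $\rk_{\Pf} E_H \geq 2^b$, by Claim (ii).
\end{proof}

\subsection{The complexity of counting} \label{counting section}

We remove the weights by working modulo a large integer, as in Valiant's treatment of the permanent \cite{V2}.

\begin{Theorem} \label{sat}
There is a polynomial time algorithm with the following input and output.
The input is a formula $\varphi$ over $\wedge, \vee, \neg$ in $b \geq 1$ variables, and a closed connected surface $\Sigma$ with $2 - \chi(\Sigma) = b$.
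The output is a simple bipartite graph $G$ of maximum degree at most $3$, with an embedding in $\Sigma$, such that
$$\#\{\text{perfect matchings of } G\} \equiv \#\{y \in \{0,1\}^b : \varphi(y) \text{ is true}\} \pmod{4^b+1}.$$
\end{Theorem}

\begin{proof}
(i) We first express $\varphi$ by a program of linear size.
We construct an acyclic quiver with a source and two terminal vertices, `true' and `false'.
For each $y \in \{0,1\}^b$, exactly one path from the source to a terminal will have label $1$, all the others will have label $0$, and this path will end at $\varphi(y)$.

For the variable $y_h$, take an arrow labeled $y_h$ to `true', and an arrow labeled $1-y_h$ to `false'.
For a negation, exchange the terminals.
For $\varphi_1 \wedge \varphi_2$, identify the terminal `true' of $\varphi_1$ with the source of $\varphi_2$, and merge the two terminals `false'.
Treat $\vee$ dually.
With `true' as the sink, the value of the program on $\{0,1\}^b$ is the indicator function of $\varphi$.

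(ii) Set $R = \ZZ/(4^b+1)$.
Then $2$ is invertible in $R$, and $\iota := 2^b$ satisfies $\iota^2 = -1$.
Apply Theorem \ref{converse} to the $2 \times 2$ matrix whose upper entry is the program from (i).
We obtain a bipartite graph embedded in $\Sigma$ whose matching sum is the number of satisfying assignments, as an element of $R$.

(iii) Lift the weights to integers between $0$ and $4^b$, and delete the edges of weight $0$.
Consider an edge of weight $2u + \epsilon$, with $u \geq 1$ and $\epsilon \in \{0,1\}$.
By Lemma \ref{moves}, we may replace it by a path with weights $u,1,2$, in parallel with an edge of weight $1$ if $\epsilon = 1$.
The edge of weight $2$ may in turn be replaced by two parallel edges of weight $1$.
Repeating this with $u$, each original edge is replaced by $O(b)$ edges of weight $1$.
A last application of Lemma \ref{moves} makes the graph simple, with degrees at most $3$.
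\end{proof}

The \textit{strong exponential time hypothesis} asserts that for each $\varepsilon > 0$ there is a $k$ such that satisfiability of $k$-CNF formulas in $N$ variables cannot be decided in time $O((2-\varepsilon)^N)$ \cite{IP}.

\begin{Corollary} \label{seth}
Suppose that, for some $0 < \varepsilon < 1$, the perfect matchings of $n$-vertex bipartite graphs of maximum degree at most $3$, given with an embedding, can be counted in time
\begin{itemize}
\item $(4-\varepsilon)^g n^{O(1)}$ on the orientable surfaces, where $g$ is the genus; or
\item $(2-\varepsilon)^b n^{O(1)}$ on the non-orientable surfaces, where $b$ is the number of crosscaps.
\end{itemize}
Then there is a $\gamma < 2$ such that the satisfying assignments of every formula $\varphi$ in $N$ variables can be counted in time $\gamma^N |\varphi|^{O(1)}$.
In particular, the strong exponential time hypothesis is false.
\end{Corollary}

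\begin{proof}
Take $b = N$.
In the orientable case, if $N$ is odd, add an unused variable and take $b = N+1$; this doubles the count.
The number of satisfying assignments is at most $2^b < 4^b+1$, and so it is determined by the congruence in Theorem \ref{sat}.
The claim follows with $\gamma = \sqrt{4-\varepsilon}$ or $\gamma = 2-\varepsilon$, respectively.
For fixed $k$, a $k$-CNF formula without repeated clauses has size polynomial in $N$, and $\gamma$ does not depend on $k$.
\end{proof}

\begin{Remark}
The formula of Theorem \ref{upper} counts perfect matchings in time $2^b n^{O(1)}$ \cite{GL,T}, and so the bases in Corollary \ref{seth} are sharp.
This corollary is the only place where a complexity hypothesis appears.
It needs only the weaker assumption that the solutions of arbitrary formulas cannot be counted exponentially faster than by exhaustive search.
\end{Remark}

\end{document}
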